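\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\mult}{mult}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{ques}[prop]{Question}
\newtheorem{defi}[prop]{Definition}

\title[Severi's bound is asymptotically sharp]{Severi's bound is asymptotically sharp on surfaces without rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

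\begin{abstract}
Let $L$ be an ample line bundle on a smooth complex projective surface without rational curves. We prove that $|kL|$ contains irreducible curves with $\delta$ independent nodes for all $\delta\le\dim|kL|-o(k)$. For a surface with a smooth ample canonical curve and $L$ proportional to the canonical class, the error term is bounded. The method is to deform \'etale covers of curves until the holomorphic $2$-forms account for the whole obstruction space.
\end{abstract}

\maketitle

\section{Introduction}

How many nodes can an irreducible curve in a given linear system on a surface have? A count of parameters predicts the answer, but on surfaces of general type the prediction has been confirmed only in special families. In this paper we settle the asymptotic form of the problem for all surfaces without rational curves (Theorem \ref{th-main}). For pluricanonical systems on surfaces with a smooth ample canonical curve, we solve it up to an additive constant (Theorem \ref{th-can}). Our tools are cyclic \'etale covers of curves and the cosections of the obstruction sheaf defined by holomorphic $2$-forms.

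Let $X$ be a smooth connected projective surface over $\CC$ with canonical bundle $K$. The \emph{Severi variety} $V_\delta(L)\subset|L|$ consists of the integral curves whose singularities are exactly $\delta$ nodes. Such a curve is \emph{regular} if its nodes impose independent conditions on $H^0(X,L)$. At a regular curve, $V_\delta(L)$ is smooth of codimension $\delta$ and the nodes can be smoothed one at a time. Let $\delta(L)$ be the largest number of nodes of a regular curve in $|L|$. Then regular curves exist precisely for $0\le\delta\le\delta(L)$, and we have Severi's bound
\begin{equation}\label{eq-bound}
\delta(L)\le\dim|L|.
\end{equation}
The existence problem for Severi varieties asks how close to equality one can get.

In 1921, Severi \cite{Sev} treated the plane, where the constraint is instead that the genus be nonnegative. Tannenbaum \cite{Tan} extended his method to other rational surfaces in 1980. For general polarized K3 surfaces, equality in \eqref{eq-bound} is due to Mori and Mukai \cite{MM} and to Chen \cite{Chen}. General abelian and Enriques surfaces are studied in \cite{KLM} and \cite{CDGK}. On surfaces of general type, Chiantini and Sernesi \cite{CS} gave criteria for a given nodal curve to be regular. In 1999, Chiantini and Ciliberto \cite{CC} proved equality in \eqref{eq-bound} for $\cO(k)$, $k\ge d$, on a \emph{general} surface of degree $d\ge4$ in $\PP^3$. These existence theorems for irrational surfaces rely on specializing the surface, so they do not apply to a prescribed surface, or to a rigid one.

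For an arbitrary surface and an ample $L$, one can place the nodes at general points, as in \cite{AH,KT,CFZ}. This costs three conditions per node and reaches about a third of $\dim|kL|$. One can also smooth reducible curves in Severi's manner, which gives $\delta(kL)\ge\dim|kL|-O(k)$ (see Lemma \ref{lem-fill}). To see why the linear term matters, let $g$ be the geometric genus of a curve in $V_\delta(kL)$. For large $k$, Riemann-Roch gives
\begin{equation}\label{eq-RR}
\dim|kL|-\delta=(g-1-kK\cdot L)+\chi(\cO_X)-1.
\end{equation}
The least genus allowed by \eqref{eq-bound} is thus linear in $k$, and an error $O(k)$ leaves even its leading coefficient undetermined. Our main result removes this error.

\begin{theo}\label{th-main}
Let $X$ be a smooth projective surface which contains no rational curve, and let $L$ be ample. Then
\[\delta(kL)=\dim|kL|-o(k)\qquad(k\to\infty).\]
Equivalently, the least geometric genus of a regular nodal curve in $|kL|$ is $kK\cdot L+o(k)$.
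\end{theo}

This covers every polarization on compact ball quotients, Kodaira fibrations, surfaces with finite Albanese map and Kobayashi hyperbolic surfaces. In the canonical direction we can allow rational curves and obtain a much smaller error.

\begin{theo}\label{th-can}
Suppose that $K$ is ample and numerically equivalent to a smooth curve. Let $L$ be an ample line bundle numerically proportional to $K$. Then there is a constant $c$ such that $V_\delta(kL)$ contains a regular curve whenever $k\ge1$ and $0\le\delta\le\dim|kL|-c$.
\end{theo}

In particular, apart from a bounded number of values of $\delta$ for each $k$, the theorem of Chiantini and Ciliberto holds for \emph{every} smooth complete intersection surface of general type.

For an integral curve $R\subset X$ of geometric genus $g(R)$, put
\[e(R)=g(R)-1-K\cdot R.\]
This is the virtual dimension of the space of deformations of its normalization map. We write $x^\pm=\max(\pm x,0)$. Theorem \ref{th-main} will be deduced from the following inequality, which is valid on all surfaces.

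\begin{theo}\label{th-ineq}
Suppose that the ample line bundle $L$ is numerically equivalent to $\sum c_iR_i$, where the $c_i$ are positive real numbers and the $R_i$ are integral curves of positive geometric genus, with arbitrary singularities. Then
\[\limsup_{k\to\infty}\frac{\dim|kL|-\delta(kL)}{k}\le\sum c_i\,e(R_i)^+.\]
\end{theo}

Here is an outline of the argument. For an immersion $f:C\to X$ with normal bundle $N_f$, each holomorphic $2$-form defines a functional on the obstruction space $H^1(N_f)=H^0(f^*K)^\vee$. When there are no other functionals, $f$ is unobstructed. We can reach this situation by attaching very ample curves to $C$, at a cost proportional to $h^1(N_f)+1$. On a well chosen cyclic \'etale cover of $C$ of degree $d$, the obstruction space has dimension $d\,\chi(N_f)^-+O(\log d)$. So the cost becomes negligible if $\chi(N_f)\ge0$. A smooth canonical curve has $\chi(N_f)=0$, and this leads to Theorem \ref{th-can}.

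In general we must work with curves that have cusps or negative virtual dimension. We control the cusps by minimizing their number per unit degree among covers and deformations. We absorb a curve of negative virtual dimension into a moving curve by gluing a large cover of it at just enough points. This gives Theorem \ref{th-ineq}. Finally, if $X$ has no rational curves, the right side of that inequality can be made arbitrarily small.

Several ingredients are borrowed. The role of $2$-forms is the semiregularity principle of Severi, Bloch \cite{Blo} and Ran \cite{Ran2}, which we phrase in terms of the cosections of Kiem and Li \cite{KL}. Attaching curves to remove obstructions is the comb technique of \cite[II.7]{Kol} and \cite{GHS}. Lemma \ref{lem-AC} adapts a lemma of Arbarello and Cornalba \cite{AC}; see also \cite{DS}. Smoothing a union of curves by a dimension count is familiar from work on K3 surfaces \cite{BHT,LL,CGL}.

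We do not prove equality in \eqref{eq-bound}, and Theorem \ref{th-ineq} excludes rational curves because they have no nontrivial connected \'etale covers. The following is therefore left open.

\begin{ques}
Does Theorem \ref{th-main} hold whenever $K$ is nef? If $K$ is ample, is $\delta(kL)=\dim|kL|$ for all large $k$?
\end{ques}

\section{Deformations of maps and cosections}\label{sec2}

This section contains the deformation theory that we need. We write $[D]\in N^1(X)_\RR$ for the numerical class of a divisor, and put $p_g=h^0(K)$ and $q=h^1(\cO_X)$.

\begin{defi}
Let $C$ be a projective nodal curve, possibly disconnected. A morphism $f:C\to X$ is \emph{admissible} if it is a local embedding at each node, and every point of $C$ has an analytic neighborhood on which $f$ is injective outside a finite set.
\end{defi}

For smooth connected $C$, this says that $f$ is nonconstant and that $C$ is \'etale over the normalization of $f(C)$. We put
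\[[f]=f_*[C],\qquad e(f)=-\chi(\cO_C)-\deg f^*K.\]
Both are multiplied by $d$ under an \'etale cover of degree $d$. Gluing two points to form a node increases $e$ by one. If $f$ is the normalization of an integral curve $R$, then $e(f)=e(R)$, and adjunction gives
\begin{equation}\label{eq-adj}
e(R)\le\tfrac12(R^2-K\cdot R),
\end{equation}
with equality for smooth $R$.

Let $f$ be admissible. Its \emph{normal sheaf} $N_f$ is the cokernel of $T_C\to f^*T_X$ on the smooth locus, and is the normal bundle of the local embedding near a node. Let $B_f$ be the divisor of zeros of $df$, which lies in the smooth locus, and let $r(f)=\deg B_f$. Wedging with $df$ defines a map $N_f\to\omega_C\otimes f^*K^{-1}$, which is the adjunction isomorphism near the nodes. Its kernel is the torsion of $N_f$ and has length $r(f)$. Its image is the line bundle
\[N'_f=\omega_C\otimes f^*K^{-1}(-B_f).\]
Consequently $\chi(N_f)=e(f)$ and
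\begin{equation}\label{eq-N}
\begin{gathered}
\chi(N'_f)=e(f)-r(f),\qquad h^0(N_f)=h^0(N'_f)+r(f),\\
H^1(N_f)=H^1(N'_f)=H^0(f^*K(B_f))^\vee.
\end{gathered}
\end{equation}

If $C$ is connected, $f$ is a stable map. Let $\Def(f)$ be a small analytic neighborhood of $f$ in an \'etale chart of the stack of stable maps, with universal family $\pi:\cC\to\Def(f)$, $F:\cC\to X$. The derived dual of the complex $[f^*\Omega_X\to\Omega_C]$ has $N_f$ as its only cohomology sheaf. So the tangent space is $H^0(N_f)$, the obstructions lie in $H^1(N_f)$, and
\begin{equation}\label{eq-low}
\dim\Def(f)\ge e(f)
\end{equation}
(see \cite{Beh,GHS}).

\begin{lemm}\label{lem-open}
Small deformations of an admissible map are admissible.
\end{lemm}

\begin{proof}
Being a local embedding is an open condition, so by compactness it suffices to work near a smooth point $x\in C$. Choose a closed disc $U$ around $x$ on which $f$ is injective, and an open ball $V$ around $f(x)$ whose closure misses $f(\partial U)$. Choose a smaller closed disc $U_0$ around $x$ with $f(U_0)\subset V$, and an interior point $y$ of $U_0$ at which $df\neq0$.

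For a small deformation $f_t$, each point near $y$ is the only point of $U$ in its fiber. The component of $U\cap f_t^{-1}(V)$ containing $U_0$ is proper over $V$. Hence it is a finite cover of the normalization of its image, and the points near $y$ show that the degree is one. So $f_t$ is injective on $U_0$ outside a finite set.
\end{proof}

The normal sheaves form a sheaf $\cN$ on $\cC$. It is flat over $\Def(f)$, since locally it is either a line bundle or the cokernel of a map of vector bundles which is injective as a sheaf map on every fiber of $\pi$. In particular, $h^0(N_{f_t})$ is upper semicontinuous.

\begin{lemm}\label{lem-AC}
Let $f$ be admissible with smooth connected domain. Let $M$ be an irreducible component of $\Def(f)_{\mathrm{red}}$ and let $f'$ be a general member of $M$. Then $T_{f'}M\to H^0(N'_{f'})$ is injective, and
\[\dim M\le h^0(N'_f)+r(f)-r(f').\]
\end{lemm}

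\begin{proof}
On a dense open subset, $M$ is smooth and the kernels of the maps $T_{f'}M\to H^0(N'_{f'})$ form a subbundle of $TM$. Suppose that it is nonzero. Integrating a nonvanishing local section gives a family $F:\cC_T\to X$ over a disc $T$, with nonzero Kodaira-Spencer class, such that $dF$ has rank at most one everywhere. All members then have the same image $R$, and $F$ lifts to the normalization $\tilde R$. The map $\cC_T\to\tilde R\times T$ is \'etale by Lemma \ref{lem-open}. So the family is trivial, which is a contradiction.

It follows that $\dim M\le h^0(N_{f'})-r(f')\le h^0(N_f)-r(f')$. Now use \eqref{eq-N}.
\end{proof}

\begin{defi}
An admissible map $f$ with connected domain is \emph{semiregular} if the pullback $H^0(X,K)\to H^0(C,f^*K(B_f))$ is an isomorphism.
\end{defi}

\begin{prop}\label{pr-semi}
If $f$ is semiregular, then $\Def(f)$ is smooth of dimension $e(f)+p_g$ and its members are semiregular. Moreover, $\pi_*\cN$ is locally free and commutes with base change.
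\end{prop}

\begin{proof}
Put $M=\Def(f)$. A form $\theta\in H^0(K)$ gives a map $\cN\to\omega_\pi\otimes F^*K^{-1}\to\omega_\pi$, and hence a cosection $R^1\pi_*\cN\to R^1\pi_*\omega_\pi=\cO_M$. Together these define
\[R^1\pi_*\cN\lra H^0(K)^\vee\otimes\cO_M.\]
The source commutes with base change, and on the fiber at $f$ this map is dual to the pullback, so it is an isomorphism there. Since the target is free, it is an isomorphism near $f$ by Nakayama's lemma. Thus nearby maps are semiregular and $R^1\pi_*\cN$ is locally free. This implies the assertion about $\pi_*\cN$.

For a family $f_n$ over $\CC[t]/(t^{n+1})$, the first order deformations of $f_n$ are given by $H^0(N_{f_n})$. By base change, $H^0(N_{f_n})\to H^0(N_{f_{n-1}})$ is surjective. The $T^1$-lifting theorem \cite{Ran1,Kaw} says that this surjectivity for all $n$ and $f_n$ implies that $M$ is smooth. Its dimension is $h^0(N_f)=e(f)+p_g$.
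\end{proof}

\section{Construction of nodal curves}\label{sec3}

In this section we turn admissible maps with small obstruction spaces into regular nodal curves, and we prove Theorem \ref{th-can}.

Fix a very ample line bundle $H$ such that $H-K$ is ample, $H^2>K\cdot H+3$, and all subschemes of length at most $3$ impose independent conditions on $|H|$. For such a subscheme $E$, Kodaira vanishing gives
\begin{equation}\label{eq-H}
H^1(\cI_E\otimes H)=H^2(\cI_E\otimes H)=0.
\end{equation}
Degrees of classes and of maps to $X$ are taken with respect to $H$.

\subsection{Smoothing a comb}

We call an integral curve $\Gamma\subset X$ \emph{good} if it is nodal and its normalization map is semiregular with globally generated normal bundle. Note that $e(\Gamma)\ge-p_g$ for such a curve.

\begin{prop}\label{pr-comb}
There is a constant $c_0\ge1$, depending only on $X$ and $H$, with the following property. Let $f:C\to X$ be admissible, where $C$ is smooth with $n$ connected components, and put $m=h^1(N_f)+6n$. Then there is a good curve $\Gamma$ with
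\[[\Gamma]=[f]+(m+1)[H],\qquad e(f)\le e(\Gamma)\le e(f)+c_0(m+1).\]
\end{prop}

\begin{proof}
\emph{Step 1: the comb.} Let $G_i$ be the restriction of $f^*K(B_f)$ to the component $C_i$, and put $h_i=h^0(G_i)$, so that $\sum h_i=h^1(N_f)$. A general effective divisor $D_i$ of degree $h_i+6$ on $C_i$ satisfies
\begin{equation}\label{eq-D}
H^0(G_i(E-D_i))=0\quad\text{for all effective $E$ of degree at most $3$}.
\end{equation}
Indeed, the pairs $(E,[s])$ with $\deg E=3$ and $0\ne s\in H^0(G_i(E))$ form a family of dimension at most $h_i+5$, and the zero divisor of each $s$ has finitely many effective subdivisors.

Choose a smooth $A_0\in|H|$ which is not a component of $f(C)$. We may assume that $D=\sum D_i$ consists of $m$ distinct points outside $B_f$ and $f^{-1}(A_0)$. For each $x\in D$, choose a smooth $A_x\in|H|$ through $f(x)$, transverse to $df(T_xC)$ and to $A_0$, so that the sets $A_x\cap A_0$ are pairwise disjoint. Glue $A_x$ to $C$ at $x$, and to $A_0$ at all $H^2$ points of $A_x\cap A_0$. We obtain a connected nodal curve $\hat C$ and an admissible map $\hat f:\hat C\to X$ with
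\[e(\hat f)=e(f)+\tfrac12(m+1)(H^2-K\cdot H)+m(H^2+1).\]
It remains to show that the image of a general deformation of $\hat f$ is a good curve, onto which the deformation maps birationally.

\emph{Step 2: the obstruction space.} Let $E$ be an effective Cartier divisor on $\hat C$ of degree at most $3$ on each component. We claim that
\begin{equation}\label{eq-iso}
H^0(X,K)\lra H^0(\hat C,\hat f^*K(B_f+E))
\end{equation}
is an isomorphism. Let $E_0=E|_{A_0}$. By \eqref{eq-H} and the sequence
\[0\lra\cO_X\lra\cI_{E_0}\otimes H\lra H|_{A_0}(-E_0)\lra0,\]
we have $h^0(K|_{A_0}(E_0))=h^1(H|_{A_0}(-E_0))=p_g$. Since $H^0(K-H)=0$, the map $H^0(K)\to H^0(K|_{A_0}(E_0))$ is an isomorphism. So it suffices to show that a section of $\hat f^*K(B_f+E)$ which vanishes on $A_0$ is zero. It vanishes at $H^2>K\cdot H+3$ points of each $A_x$, and hence on $A_x$. It then vanishes on $D$, and hence on $C$ by \eqref{eq-D}. This proves the claim.

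In particular, $\hat f$ is semiregular. Write $N=N_{\hat f}$. For any three points $x,y,z\in\hat C$, not necessarily distinct, put $I=\fm_x\fm_y\fm_z$. We claim that
\begin{equation}\label{eq-three}
H^0(N)\lra H^0(N/IN)\quad\text{is surjective}.
\end{equation}
There is a divisor $E$ as above whose ideal lies in $I$; at a node $uv=0$ one uses the divisor of $u+v$. The maps $H^1(N(-E))\to H^1(IN)\to H^1(N)$ are surjective, and the outer spaces have dimension $p_g$ by \eqref{eq-iso}. So the second map is injective, which gives \eqref{eq-three}.

\emph{Step 3: the general deformation.} By Proposition \ref{pr-semi}, $M=\Def(\hat f)$ is smooth. On $\cC\times_M\cC\times_M\cC$, the maps \eqref{eq-three} are the fibers of a map of coherent sheaves whose source is the pullback of $\pi_*\cN$. The support of its cokernel is proper over $M$ and misses the central fiber. After shrinking $M$, we therefore have \eqref{eq-three} for all members.

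At a node $x$, the space $N/\fm_xN$ is the space of first order smoothings of $x$. So a general member $f':C'\to X$ has smooth connected domain. Since $T_{f'}M=H^0(N_{f'})$, Lemma \ref{lem-AC} shows that $N_{f'}$ has no torsion. Thus $f'$ is an immersion.

Suppose that the general member has distinct points $x_1,\dots,x_j$ with a common image $p$. By generic smoothness, we can choose these points holomorphically over some open subset of $M$. Differentiating, we find that for every $s\in H^0(N_{f'})$ the values $s(x_i)\in T_pX/df'(T_{x_i}C')$ come from a single vector of $T_pX$. This contradicts \eqref{eq-three} if $j=3$, or if $j=2$ and the two tangent lines coincide. Hence $f'$ is birational onto a nodal curve $\Gamma$. It is semiregular by Proposition \ref{pr-semi}, and $N_{f'}$ is globally generated by \eqref{eq-three}.
\end{proof}

\subsection{Reaching a given linear system}

The next lemma is a form of Severi's smoothing argument.

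\begin{lemm}\label{lem-add}
Let $\Gamma$ be an integral nodal curve with semiregular normalization map. Let $A$ be a very ample divisor with $H^1(\cO_X(A))=0$ and $\Gamma\cdot A\ge a:=|K\cdot A|+2$. Then $|\Gamma+A|$ contains a regular integral nodal curve $\Gamma'$ with semiregular normalization map and
\[e(\Gamma')=e(\Gamma)+\tfrac12(A^2-K\cdot A)+a.\]
\end{lemm}

\begin{proof}
Let $\nu$ be the normalization map of $\Gamma$ and $\Delta_0$ its set of nodes. We have the exact sequence
\begin{equation}\label{eq-cond}
0\lra\cO_X\lra\cI_{\Delta_0}(\Gamma)\lra\nu_*N_\nu\lra0.
\end{equation}
Semiregularity means that $H^0(K-\Gamma)=0$ and $h^1(N_\nu)=p_g$. Hence $H^1(N_\nu)\to H^2(\cO_X)$ is an isomorphism, and $H^1(\cO_X)\to H^1(\cI_{\Delta_0}(\Gamma))$ is surjective.

Take $A$ smooth and transverse to $\Gamma$, away from the nodes. Choose a set $G$ of $a$ points of $\Gamma\cap A$, and let $\Delta$ consist of all other nodes of $\Gamma+A$. For $p\in G$, consider
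\[0\lra\cI_{\Delta_0}(\Gamma)\lra\cI_{\Delta\cup\{p\}}(\Gamma+A)\lra\cO_A(A+G-p)\lra0.\]
The last term has degree greater than $\deg\omega_A$. So the equation of $\Gamma+A$ induces a surjection from $H^1(\cO_X)$ onto $H^1$ of the middle term. This map factors through $H^1(\cO_X(A))=0$, because $\Delta\cup\{p\}\subset\Gamma$. Therefore $H^1(\cI_{\Delta\cup\{p\}}(\Gamma+A))=0$.

Near $\Gamma+A$, the curves which retain a given node are cut out by one equation, whose differential is evaluation at that node. So the curves which retain all of $\Delta$ form a smooth germ, and its general member $\Gamma'$ retains no node in $G$. The normalization of $\Gamma'$ is a smoothing of the partial normalization of $\Gamma+A$ at $\Delta$, which is connected. Thus $\Gamma'$ is integral and $e(\Gamma')$ is as stated. If $\Delta'$ is its set of nodes, then $H^1(\cI_{\Delta'}(\Gamma'))=0$ by semicontinuity. This gives regularity. Together with $H^0(K-\Gamma')=0$ and \eqref{eq-cond} for $\Gamma'$, it also gives semiregularity.
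\end{proof}

Given an ample $L$, fix a rational polyhedral cone $\Sigma\subset N^1(X)_\RR$ which contains $[L]$ in its interior and whose nonzero elements are ample.

\begin{lemm}\label{lem-fill}
There is a constant $c_1$ with the following property. Let $\Gamma$ be a good curve and $P$ a line bundle with $[P]-[\Gamma]\in\Sigma$. If $\deg\Gamma$ and $\deg(P-\Gamma)$ are at least $c_1$, then $|P|$ contains a regular integral nodal curve $\Gamma'$ with
\[e(\Gamma')\le e(\Gamma)+c_1\deg(P-\Gamma).\]
\end{lemm}

\begin{proof}
The semigroup of integral classes in $\Sigma$ has finitely many generators. For a sufficiently large $b$, any line bundle $A$ whose class is a sum of at least $b$ generators satisfies $[A-K]=4\gamma+(\text{nef})$ for some generator $\gamma$. Then $H^1(A)=0$ by Kodaira vanishing. Also $(A-K)^2\ge16$ and $A-K$ has degree at least $4$ on every curve, so $A$ is very ample by Reider's theorem \cite{Rei}.

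If $c_1$ is large, we can write $P(-\Gamma)=A_1\otimes\dots\otimes A_l$ with $1\le l\le\deg(P-\Gamma)$, where each $[A_i]$ is a sum of between $b$ and $2b$ generators. Only finitely many classes $[A_i]$ can occur, so $\Gamma\cdot A_i\ge|K\cdot A_i|+2$ once $c_1$ is large. Now apply Lemma \ref{lem-add} $l$ times. Each step increases $e$ by a bounded amount.
\end{proof}

\subsection{Cyclic \'etale covers}

Put $s(d)=\sum_{n\mid d}1/n$, so that $s(d)\le1+\log d$.

\begin{lemm}\label{lem-cover}
Let $N$ be a line bundle on a smooth connected projective curve $C$ of genus $g\ge1$. There is a constant $c$ such that, for every $d\ge1$, some connected \'etale cover $u:C_d\to C$ of degree $d$ satisfies
\[h^0(u^*N)\le d\,\chi(N)^++c\,s(d),\qquad h^1(u^*N)\le d\,\chi(N)^-+c\,s(d).\]
\end{lemm}

\begin{proof}
On $J=\Pic^0(C)$, the function $\eta\mapsto h^0(N\otimes\eta)$ is bounded, and it equals $\chi(N)^+$ outside some reduced divisor $W$. Embed $J$ in a projective space. The pushforward of $W$ under multiplication by $n$ has degree $n^{2g-2}\deg W$, and its multiplicity at the origin is at least $\#(W\cap J[n])$. So the proportion of $J[n]$ lying in $W$ is at most $\deg W/n^2$.

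Choose $\eta\in J[d]$ uniformly at random. If $j\in\ZZ/d$ has order $n$, then $\eta^j$ is uniformly distributed in $J[n]$. The expected number of $j$ with $\eta^j\in W$ is therefore at most $s(d)\deg W$. The probability that $\eta$ has order exactly $d$ is $\prod_{p\mid d}(1-p^{-2g})\ge6/\pi^2>1/2$. Hence some $\eta$ of order $d$ has at most $2s(d)\deg W$ of its powers in $W$. The associated cyclic cover is connected and $u_*\cO_{C_d}=\bigoplus_j\eta^j$. This gives the first inequality, and the second follows from $\chi(u^*N)=d\,\chi(N)$.
\end{proof}

If $f:C\to X$ is admissible with $C$ as in the lemma, we write $f_d=f\circ u$, where $u$ is the cover chosen for $N=N'_f$. Then $f_d$ is admissible, $r(f_d)=d\,r(f)$ and $N'_{f_d}=u^*N'_f$.

\begin{proof}[Proof of Theorem \ref{th-can}]
Let $f:Z\hookrightarrow X$ be a smooth curve with $[Z]=[K]$. It is connected of genus $K^2+1$, and $e(f)=r(f)=0$. For $d\ge2$ we have
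\[\sum_{j=1}^{d-1}s(j)\le(d-1)\sum_{n\ge1}n^{-2}<2(d-1).\]
So we can write $d=d'+d''$ with $d',d''\ge1$ and $s(d')+s(d'')<4$. The disjoint union of $f_{d'}$ and $f_{d''}$ has $e=0$, and by Lemma \ref{lem-cover} the dimension of its obstruction space is bounded independently of $d$. Proposition \ref{pr-comb} gives good curves $\Gamma_d$ with $[\Gamma_d]=d[K]+m_d[H]$, where $m_d$ and $e(\Gamma_d)$ are bounded.

Since $[K]$ lies in the interior of $\Sigma$, there is a $\lambda_0$ such that $\lambda[K]-m_d[H]$ lies in $\Sigma$ and has degree at least $c_1$, for all $\lambda\ge\lambda_0$ and all $d$. For large $k$, choose $d$ so that $k[L]=(d+\lambda)[K]$ with $\lambda_0\le\lambda<\lambda_0+1$. By Lemma \ref{lem-fill}, $|kL|$ contains a regular nodal curve for which $e$ is bounded above independently of $k$. By \eqref{eq-RR}, this proves the theorem for large $k$. Enlarging $c$ makes it vacuous for the remaining $k$.
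\end{proof}

\section{A proof of Theorem \ref{th-ineq}}\label{sec4}

In this section we study the least value of $e$ that good curves can have in a given numerical direction. Consider all limits
\[(\alpha,\lambda)=\lim_{n\to\infty}t_n\,([\Gamma_n],e(\Gamma_n))\in N^1(X)_\RR\times\RR,\]
where the $\Gamma_n$ are good curves, $t_n>0$ and $t_n\to0$. These limits form a closed cone, on which $\lambda\ge0$. Let $\varphi(\alpha)$ be the least $\lambda$ for which $(\alpha,\lambda)$ lies in this cone, and put $\varphi(\alpha)=\infty$ if there is none. The function $\varphi$ is positively homogeneous and lower semicontinuous.

\subsection{Reducing the ramification}

Let $\mathcal A$ be the set of admissible maps whose domain is smooth and connected of positive genus. We say that $f,g\in\mathcal A$ are \emph{similar} if $([g],e(g))$ is a positive multiple of $([f],e(f))$.

\begin{lemm}\label{lem-min}
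For every $f\in\mathcal A$ and $\epsilon>0$, there is a $g\in\mathcal A$ similar to $f$ such that
\[\dim\Def(g_d)\le d\,\bigl((e(g)-r(g))^++\epsilon\deg g\bigr)\quad\text{for all large }d.\]
\end{lemm}

\begin{proof}
Among the maps similar to $f$, choose $g$ so that $r(g)/\deg g$ is within $\epsilon/2$ of the infimum. A general member $g'$ of any component of $\Def(g_d)$ is again similar to $f$, by Lemma \ref{lem-open}. Hence $r(g_d)-r(g')\le\frac\epsilon2d\deg g$. By Lemma \ref{lem-cover},
\[h^0(N'_{g_d})\le d\,(e(g)-r(g))^++O(\log d).\]
The assertion now follows from Lemma \ref{lem-AC}.
\end{proof}

\begin{prop}\label{pr-pos}
If $f\in\mathcal A$ and $e(f)>0$, then $\varphi([f])\le e(f)$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem-min} with $\epsilon<e(f)/\deg f$. Comparing with \eqref{eq-low}, we get
\[\epsilon\deg g<e(g)\le(e(g)-r(g))^++\epsilon\deg g.\]
So $\chi(N'_g)=e(g)-r(g)>0$, and Lemma \ref{lem-cover} gives $h^1(N_{g_d})=O(\log d)$. By Proposition \ref{pr-comb}, there are good curves $\Gamma_d$ with $\frac1d([\Gamma_d],e(\Gamma_d))\to([g],e(g))$. Thus $\varphi([g])\le e(g)$, and we conclude by homogeneity.
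\end{proof}

\subsection{Absorbing a curve}

\begin{prop}\label{pr-abs}
Let $R$ be an integral curve of positive geometric genus. Suppose that $\varphi(\alpha)<\infty$ and that $\tau>0$ satisfies
\[\tau\,e(R)^-<\min\Bigl(\varphi(\alpha),\ \frac{\alpha\cdot R}{\deg R}\Bigr).\]
Then $\varphi(\alpha+\tau[R])\le\varphi(\alpha)+\tau\,e(R)^+$.
\end{prop}

\begin{proof}
Let $\epsilon>0$ be so small that
\begin{equation}\label{eq-eps}
\tau\,(e(R)^-+\epsilon\deg R)<\frac{\alpha\cdot R}{\deg R}.
\end{equation}
Apply Lemma \ref{lem-min} to the normalization of $R$. We obtain a map $g$ with $([g],e(g))=b\,([R],e(R))$ for some $b>0$. Its image $R'$ has class $(\deg R'/\deg R)[R]$.

Choose good curves $\Gamma_n$ and $t_n\to0$ with $t_n([\Gamma_n],e(\Gamma_n))\to(\alpha,\varphi(\alpha))$, and let $\nu_n$ be the normalization maps. The space $\Def(\nu_n)$ is smooth and $N_{\nu_n}$ is globally generated, so the universal map to $X$ is a submersion. After replacing $\Gamma_n$ by a general small deformation, we may assume that $\nu_n$ is transverse to $R'$ and avoids its singular points.

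Put $h_n=g_{d_n}$, where $d_n=\lfloor\tau/(bt_n)\rfloor$. Then $t_n([h_n],e(h_n))\to\tau([R],e(R))$, and for large $n$
\[\dim\Def(h_n)\le e(h_n)^++\epsilon\deg h_n.\]
Let $a_n$ be the least integer greater than $e(h_n)^-+\epsilon\deg h_n+p_g$. Then $t_na_n$ tends to the left side of \eqref{eq-eps}. Since $\deg R'\ge1$, we have $a_n\le\Gamma_n\cdot R'$ for large $n$.

Choose $a_n$ points of $\nu_n^{-1}(R')$. At most two of them have the same image, while $h_n$ is unramified of degree at least two over the smooth locus of $R'$. So we can glue them to distinct points of the domain of $h_n$ with the same images. This gives an admissible map $\hat f_n$ whose domain has two smooth components meeting in $a_n$ nodes. By \eqref{eq-low} and Proposition \ref{pr-semi},
\[\dim\Def(\hat f_n)\ge e(\Gamma_n)+e(h_n)+a_n>\dim\Def(\nu_n)+\dim\Def(h_n).\]
A small deformation which retains all the nodes is determined by its two components, because each node is a transverse intersection of two given branches. Hence some small deformation smooths at least one node. Its domain is irreducible, and by Lemma \ref{lem-open} its normalization is a map $f_n\in\mathcal A$. We have
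\[[f_n]=[\Gamma_n]+[h_n],\qquad e(\Gamma_n)+e(h_n)<e(f_n)\le e(\Gamma_n)+e(h_n)+a_n.\]
Since $\varphi(\alpha)+\tau e(R)>0$, the lower bound is positive for large $n$. Proposition \ref{pr-pos} and lower semicontinuity now give
\[\varphi(\alpha+\tau[R])\le\liminf t_ne(f_n)\le\varphi(\alpha)+\tau\,e(R)^++\epsilon\tau\deg R.\]
Finally, let $\epsilon\to0$.
\end{proof}

\begin{coro}\label{cor-phi}
In the situation of Theorem \ref{th-ineq}, $\varphi([L])\le\sum c_i\,e(R_i)^+$.
\end{coro}

\begin{proof}
A smooth member of a large multiple of $L$ has positive genus and $e>0$. So $\varphi([L])$ is finite by Proposition \ref{pr-pos}, and we may assume that it is positive. For $\alpha$ near $[L]$, the numbers $\varphi(\alpha)$ and $\alpha\cdot R_i$ are then bounded below by a positive constant. Hence, for small $t>0$, we can apply Proposition \ref{pr-abs} to the curves $R_i$ in turn, with $\tau=tc_i$, starting from $\alpha=[L]$. The result is
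\[(1+t)\,\varphi([L])=\varphi\Bigl([L]+t\sum c_i[R_i]\Bigr)\le\varphi([L])+t\sum c_i\,e(R_i)^+.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-ineq}]
Let $0<\epsilon<1$. By the definition of $\varphi$, there are a good curve $\Gamma$ and $t>0$ with the following properties, where $\beta=[\Gamma]+(p_g+6)[H]$. The class $[L]-(1-\epsilon)t\beta$ lies in the interior of $\Sigma$ and has degree at most $2\epsilon\deg L$, and
\[t\,\bigl(e(\Gamma)+c_0(p_g+6)\bigr)\le\varphi([L])+\epsilon.\]
For large $k$, put $d=\lfloor(1-\epsilon)tk\rfloor$ and apply Proposition \ref{pr-comb} to $d$ disjoint copies of the normalization of $\Gamma$. Here $m=d(p_g+6)$, so we get a good curve $\Gamma_k$ with
\[[\Gamma_k]=d\beta+[H],\qquad e(\Gamma_k)\le k\,(\varphi([L])+\epsilon)+c_0.\]
The class $k[L]-[\Gamma_k]$ stays within bounded distance of $k([L]-(1-\epsilon)t\beta)$. So Lemma \ref{lem-fill} applies for large $k$, and $|kL|$ contains a regular nodal curve with
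\[e\le k\,(\varphi([L])+\epsilon+2c_1\epsilon\deg L)+O(1).\]
Since $\epsilon$ is arbitrary, the theorem follows from \eqref{eq-RR} and Corollary \ref{cor-phi}.
\end{proof}

\section{A proof of Theorem \ref{th-main}}\label{sec5}

Throughout this section, $X$ contains no rational curve. In particular $K$ is nef, by Mori's cone theorem. For a class $\alpha$ in the cone generated by curves, put
\[\psi(\alpha)=\inf\Bigl\{\sum c_i\,e(R_i)^+\ \Big|\ \alpha=\sum c_i[R_i],\ c_i>0,\ R_i\text{ integral}\Bigr\}.\]
This function is convex, homogeneous and finite. Hence it is continuous on the interior of the cone, which contains the ample classes. We will show that it vanishes there, treating Picard number $\rho\ge2$ and $\rho=1$ separately.

\begin{lemm}\label{lem-rho2}
If $\rho\ge2$, then $\psi$ vanishes on ample classes.
\end{lemm}

\begin{proof}
Every pseudoeffective class is a finite sum of classes on extremal rays of the pseudoeffective cone. By subadditivity and continuity, it suffices to write each nonzero extremal class $\xi$ as a limit of classes on which $\psi$ tends to zero. Pseudoeffective classes of positive square are interior points, so $\xi^2\le0$. If $\xi$ is a multiple of the class of an integral curve $R$, then $e(R)\le0$ by \eqref{eq-adj} and we are done. Otherwise, by extremality,
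\begin{equation}\label{eq-ext}
\xi-\epsilon[R]\text{ is not pseudoeffective, for any integral curve $R$ and any }\epsilon>0.
\end{equation}

Choose effective divisors $D_n$ and $t_n>0$ with $t_n[D_n]\to\xi$. Fix a point $x\in X$. We may assume that $D_n$ has the largest multiplicity $m_n$ at $x$ among the members of $|D_n|$. Write $D_n=\sum_i b_{ni}R_{ni}$ with $R_{ni}$ integral, and put $b_n=\sum_ib_{ni}$. Let $\mu:\tilde X\to X$ be the blow-up at $x$, with exceptional curve $E$ and canonical class $\tilde K$, and denote strict transforms by a tilde.

By maximality, $H^0(\tilde D_n-E)=0$. Restriction to $E$ therefore gives
\[\sum_ib_{ni}\dim|\tilde R_{ni}|\le\dim|\tilde D_n|\le m_n.\]
For an integral curve $R$ we have $\tilde K\cdot\tilde R=K\cdot R+\mult_xR$ and $h^2(\tilde R)\le p_g$. By adjunction and Riemann-Roch on $\tilde X$,
\[e(R)\le\tfrac12(\tilde R^2-\tilde K\cdot\tilde R)+\mult_xR\le\dim|\tilde R|+q+\mult_xR.\]
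Summing over the components of $D_n$, we obtain $\psi([D_n])\le2m_n+qb_n$. It remains to show that $t_nm_n$ and $t_nb_n$ tend to zero.

Suppose that $t_nm_n\ge\tau>0$ along a subsequence. Then $\gamma=\mu^*\xi-\tau[E]$ is pseudoeffective and has negative square. So $\gamma\cdot C<0$ for some integral curve $C$, and $C\ne E$ because $\gamma\cdot E=\tau$. In any sequence of effective real divisors whose classes tend to $\gamma$, the coefficient of $C$ is eventually bounded away from zero. Thus $\gamma-\epsilon[C]$ is pseudoeffective for some $\epsilon>0$. Pushing forward to $X$ contradicts \eqref{eq-ext}.

Finally, fix an integer $l$. The curves of degree at most $l$ lie in finitely many numerical classes, so by \eqref{eq-ext} their contribution to $t_nb_n$ tends to zero. The other components contribute at most $t_n\deg D_n/l$. Hence $\limsup t_nb_n\le\deg\xi/l$ for every $l$.
\end{proof}

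\begin{lemm}\label{lem-rho1}
If $\rho=1$, then $\psi$ vanishes on ample classes.
\end{lemm}

\begin{proof}
Let $u:Y\to X$ be a finite \'etale cover and $R'\subset Y$ an integral curve, and write $u_*R'=bR$ with $R$ integral. The Hurwitz formula gives
\begin{equation}\label{eq-hur}
b\,e(R)\le e(R').
\end{equation}

The class $K$ is either numerically trivial or ample. In the first case $X$ is abelian. Indeed, Enriques and bielliptic surfaces have $\rho\ge2$ \cite{BHPV}, and projective K3 surfaces contain rational curves \cite{MM}. Let $u$ be multiplication by $n$. Then $u_*[R']=n^2[R']$, so \eqref{eq-hur} gives $\psi([R'])\le e(R')^+/n^2$ for all $n$, as required.

Now let $K$ be ample, so that $\chi(\cO_X)>0$. We claim that some connected finite \'etale cover $Y$ of $X$ has a nonzero holomorphic $2$-form. If $p_g>0$, take $Y=X$. If $p_g=0$, then $q=0$ and $b_2(X)=\rho=1$, so $K^2=9=3c_2(X)$. By Yau's theorem \cite{Yau}, $X$ is a ball quotient. Its fundamental group is an infinite finitely generated linear group, and hence has a proper subgroup of finite index. The corresponding cover has $\chi(\cO_Y)\ge2$, which proves the claim.

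Let $R'$ be a component of a canonical divisor $Z$ on $Y$. If $R'^2<0$, then $R'^2\le K_Y\cdot R'$ because $K_Y$ is ample. If $R'^2\ge0$, the same inequality holds because $R'\cdot(Z-R')\ge0$. So $e(R')\le0$ by \eqref{eq-adj}, and $e(R)\le0$ for its image $R$ by \eqref{eq-hur}. Every ample class on $X$ is a positive multiple of $[R]$.
\end{proof}

By Lemmas \ref{lem-rho2} and \ref{lem-rho1}, $\psi([L])=0$. All curves on $X$ have positive geometric genus, so Theorem \ref{th-ineq} gives $\dim|kL|-\delta(kL)\le o(k)$. Together with \eqref{eq-bound} and \eqref{eq-RR}, this proves Theorem \ref{th-main}.

\end{document}
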